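# Optimal Competitive Auctions: in Polynomial Time, Online, and with Predictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal competitive ratio for selling digital goods is λ = 2.4287…, but the auction attaining it is defined by an exponentially large linear system. We attain λ+ε in near-linear time. The same auction is (λ+ε)-competitive against the envy-free benchmark for every sufficiently large supply, which proves a conjecture of Chen, Gravin and Lu asymptotically. We also determine two open ratios exactly. The optimal ratio of online auctions is 4, even when full revenue must be extracted from correct predictions. The optimal robustness of a perfectly consistent offline auction is 3.1342…, which answers the open question of Lu, Wan and Zhang.

## 1. Results

There are n bidders with positive private values v₍₁₎ ≥ … ≥ v₍ₙ₎. *Truthful* means a distribution over deterministic truthful auctions. For digital goods (unlimited supply), the standard benchmark is

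$$F(v)=\max_{k\ge2}k\,v_{(k)},$$

which is 0 if there are fewer than two bids. With ℓ ≥ 2 units, the benchmark is the envy-free revenue EFO_ℓ of Hartline and Yan [7]. It is the maximum over [2,ℓ] of the concave envelope of the function k ↦ k v₍ₖ₎ on 2 ≤ k ≤ n. An auction is *a-competitive* if its expected revenue is at least 1/a of the benchmark on every input.

In the model of Lu, Wan and Zhang [10], the seller also has a prediction v̂ of v. An auction is *perfectly consistent* if it earns Σvᵢ whenever v = v̂. It is *a-robust* if it is a-competitive against F for every v̂.

Our upper bounds use one external result.

**Known theorem** ([1]; lower bound in [4]). The optimal ratio against F with n bidders is

$$\lambda_n=1-\sum_{i=2}^n\Big(\frac{-1}{n}\Big)^{i-1}\frac{i}{i-1}\binom{n-1}{i-1}.$$

This sequence increases to λ = 2.4287…, usually quoted as 2.42.

The optimal auction solves a linear system with a constraint for every bid profile, and recent work still treats it as a theoretical black box [11]. The table lists the best previous bounds we know.

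| Problem | Previously | This paper |
|---|---|---|
| Digital goods, efficient auction | at least λ; best explicit auction 3.12 [8] | λ+ε |
| EFO_ℓ as ℓ → ∞ | between λ and λ+1; λ conjectured [2] | exactly λ |
| Online, random order | between 4 [9] and 4.12 [2] | exactly 4 |
| Online, perfectly consistent | between 4 and 8.84 [10] | exactly 4 |
| Offline, perfectly consistent | between 3 and 4.42 [10] | exactly 3.1342… |

**Theorem 1.** For every ε > 0 there is a truthful (λ+ε)-competitive digital goods auction running in time O(n log n) + O_ε(n). For all ℓ ≥ ℓ₀(ε), the same holds for ℓ units against EFO_ℓ. Hence the optimal ratio against EFO_ℓ tends to λ as ℓ → ∞.

Time is measured in arithmetic operations, including rounding and random draws.

In an *online* auction, bidders arrive in uniformly random order. Each receives an irrevocable price that depends only on earlier bids and on the predictions revealed so far.

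**Theorem 2.** There is a truthful online auction that is 4-competitive against F. There is also one that is perfectly consistent and 4-robust. Neither needs to know n.

Both are optimal, since no online auction has a ratio below 4 even for two bidders [9].

**Theorem 3.** Let r = 1.7632… solve r ln r = 1, and put

$$\alpha=2+2/r=2+2\ln r=3.1342\ldots$$

For every n ≥ 2, the optimal robustness of a truthful, perfectly consistent digital goods auction is exactly α.

**Limits.** The constants depending on ε in Theorem 1 are very large. The conjecture of [2] asserts ratio λ for every ℓ, and we prove it only in the limit.

**Credit.** Section 2 uses random sampling [5] and consensus rounding [3]. Building a large auction around a small optimal one goes back to [6]. The payment curves of Section 3 come from [1], and the telescoping argument from [2]. Choosing a bidder's rule according to the errors among the other bidders is due to [10], as is the prediction used in our lower bound.

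## 2. Proof of Theorem 1

We simulate an optimal auction on a constant number of bids. These are the highest real bids, together with identical dummy bids that stand for the rest of the market. The revenue that the simulation collects from the dummies is then collected from the real market by a lottery.

Assume that 1/ε ≥ 10 is an integer. It suffices to prove ratio λ+O(ε).

### 2.1 The core auction

**Lemma 4.** For every N there is a symmetric truthful N-bidder auction with revenue at least (1−5ε)F/λ on [0,∞)^N. Its price distributions have finite support and can be computed in time O_{N,ε}(1).

*Proof.* Put γ = 1+ε, choose an integer W with γ^W ≥ N/ε, and let P = W/ε. Let Γ = {1, γ, …, γ^{P+W}}. By the known theorem, a finite linear program gives a symmetric λ-competitive auction on Γ^N with prices in Γ ∪ {∞}.

Consider a bidder whose opponents bid u, with maximum u₁ > 0. (If u₁ = 0, make no offer.) With probability ε, offer him F(∞,u)/ε. Otherwise:

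1. Draw a shared uniform residue s modulo P.
2. Let φ be the largest γ^a with a ≡ s (mod P) and γ^{a+W} ≤ u₁.
3. Round the bids down to φΓ, raising bids below φ to φ, and use the grid auction scaled by φ.

We may assume v₍₂₎ > 0. If v₍₁₎ ≥ F(v)/ε, the first branch collects F(v) in expectation from the top bidder.

Otherwise v₍₁₎/v₍₂₎ < γ^W. Every u₁ equals v₍₁₎ or v₍₂₎, so all bidders use the same φ with probability at least 1−W/P = 1−ε. In that event φγ^W ≤ v₍₂₎ < φγ^{W+P}, so rounding reduces F by a factor of at most γ. The raised bids account for revenue at most Nφ ≤ εF/2. The expected revenue is therefore at least

$$(1-\varepsilon)^2\Big(\frac1{\gamma\lambda}-\frac\varepsilon2\Big)F\ \ge\ (1-5\varepsilon)\frac F\lambda.\qquad∎$$

### 2.2 The full auction

Place each bidder independently in a *sample* with probability ε. Sampled bidders never win. The others form the *market*.

By Chernoff's bound and a union bound, there is a multiple K₀ of 2/ε, depending only on ε, for which the following event has probability at least 1−ε.

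> 𝒢: for every j ≥ K₀/2, the number of sampled bids among the j highest lies in (1±ε)εj.

Draw K uniformly from {K₀ε^{−2h} : h = 0, …, 1/ε−1}, and put N = 2K/ε. Let K_max be the largest possible K, and set ℓ₀ = max(ε^{−3}, 2K_max/ε). Append zero bids if necessary so that n ≥ 2K_max. Digital goods are the case ℓ = ∞.

Let T be the (εK)-th highest sampled bid, or 0 if there is none. A market bidder is *high* if he bids more than T, and *low* otherwise.

Let n(p) be the number of bids that are at least p. Let n̂(p) be 1/ε times the number of sampled bids that are at least p. Let 𝒫 be the set of positive sampled bids p with n̂(p) ≥ N. For ρ ∈ [0,1] define

$$Q(\rho)=\max\Big\{\sum_{p\in\mathcal P}\nu(p)\,p\,\hat n(p):\ \nu\ge0,\ \sum_p\nu(p)\le\rho,\ \sum_p\nu(p)\hat n(p)\le(1-3\varepsilon)\ell\Big\},$$

and let ν_ρ be a maximizer. The function Q is concave, nondecreasing and piecewise linear, and Q(0) = 0. Write R = Q′.

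**Offers.** Market bidder i gets no offer if at least 2K other bidders are high. Otherwise, independently for each i:

1. Draw U uniformly from (0,1). Pad the other high bids to N−1 bids with dummies of value R(U)/N. Draw i's price from the core auction.
2. Call that price *cheap* if it is at most R(U)/N. Let aᵢ be the overall probability that step 1 produces a cheap price.
3. If the price is not cheap, offer it. If it is cheap, replace it by a *bulk* price drawn from ν_{aᵢ}/aᵢ, making no offer with the remaining probability.

Thus i is offered the bulk price p with probability ν_{aᵢ}(p).

**Allocation.** A high bidder wins if his bid meets his offer. A low bidder is a *candidate* if he has a bulk offer and his bid meets it. The first ℓ−2K candidates in index order win. Winners pay their threshold bids, which are at least their offers.

**Feasibility and truthfulness.** At most 2K high bidders win, so at most ℓ units are sold. Now fix all random seeds. A bidder's offer does not depend on his own bid. While he is low, nobody else's offer depends on his bid either. When he is high, he is exempt from the quota. So his allocation is monotone in his bid, and the auction is truthful.

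**Running time.** Let R̄ be the least nondecreasing concave function lying above the origin and the points (n̂(p), p n̂(p)), p ∈ 𝒫. Then Q(ρ) = ρR̄((1−3ε)ℓ/ρ). So Q has O(n) pieces, and after sorting we can compute Q, and any ν_ρ, in linear time. The bidders who receive offers see at most 2K+1 different multisets of other high bids. Each multiset requires O(n) calls to the core.

### 2.3 Revenue

Fix K and a sample satisfying 𝒢. The 2K highest bids include at least εK sampled bids, so fewer than 2K = εN bidders are high. Let Φ be the value of F on the high bids, and put

$$Z=\int_0^1\max(\Phi,R(U))\,dU.$$

**Step 1: the revenue is at least (1−O(ε))Z/λ.**

For each U, pad all the high bids to N bids with dummies of value R(U)/N. This profile has benchmark at least (1−ε)max(Φ,R(U)). A high bidder's simulated price is his core price in this profile. A low bidder's simulated price is distributed as that of a dummy.

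Let a(U) be the probability that a dummy's price is cheap, and let ā = ∫a. Dummies accept only cheap prices. Cheap prices yield at most a(U)R(U) from the dummies and at most εR(U) from the high bidders. By Lemma 4, the real high bidders therefore pay at least

$$(1-6\varepsilon)Z/\lambda-\varepsilon Z-\int_0^1aR. \tag{1}$$

Every low bidder has aᵢ = ā. For p ∈ 𝒫, let m(p) be the number of low bids that are at least p. By 𝒢,

$$(1-3\varepsilon)\hat n(p)\ \le\ n(p)-\varepsilon\hat n(p)-2K\ \le\ m(p)\ \le\ \hat n(p)/(1-\varepsilon).$$

So the expected number of candidates is at most (1−2ε)ℓ, while the quota is at least (1−ε)ℓ. The offers are independent. By Chebyshev's inequality, a given candidate is excluded with probability at most 1/(ε²ℓ) ≤ ε. Hence the low bidders pay at least

$$(1-4\varepsilon)Q(\bar a)\ \ge\ (1-4\varepsilon)\int_0^1aR. \tag{2}$$

The last inequality holds because R is nonincreasing and 0 ≤ a ≤ 1. Adding (1) and (2), and using ∫aR ≤ Z, completes Step 1.

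**Step 2: E[Z·1_𝒢] ≥ (1−O(ε))EFO_ℓ.**

The benchmark is a convex combination of at most two terms k v₍ₖ₎ whose mean index is at most ℓ. Replace an index k of weight w by the price p = v₍ₖ₎ with weight wk/n(p). This gives a measure ν* on at most two positive prices, each with n(p) ≥ 2, such that

$$\sum\nu^*(p)\le1,\qquad \sum\nu^*(p)n(p)\le\ell,\qquad \sum\nu^*(p)\,p\,n(p)=\mathrm{EFO}_\ell.$$

The intervals (K/2, 4K/ε) for the different choices of K are disjoint. So with probability at least 1−2ε, each of these prices is either *small*, meaning n(p) ≤ K/2, or *large*, meaning n(p) ≥ 2N. Fix such a K. Split EFO_ℓ = f_s + f_l accordingly, and let ρ be the mass of the large prices. Then

$$Z\ge Q(\rho)+(1-\rho)\Phi.$$

On 𝒢, move each large price up to the nearest sampled bid. This preserves n̂ and gives a price in 𝒫. Multiplying the weights by 1−4ε makes them feasible in the definition of Q(ρ). Thus Q(ρ) ≥ (1−5ε)f_l.

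For a small price p, on 𝒢 fewer than εK sampled bids are at least p, so p > T. Let X be the number of market bids that are at least p. Then Φ ≥ pX·1[X≥2] on 𝒢. Each of the n(p) bidders is counted whenever he and one fixed partner are in the market and 𝒢 holds. Therefore E[Φ·1_𝒢] ≥ (1−3ε)p n(p).

The small prices have total mass at most 1−ρ, so (1−ρ)E[Φ·1_𝒢] ≥ (1−3ε)f_s. This completes Step 2.

Steps 1 and 2 give the upper bounds. An ℓ-unit instance with ℓ bidders is a digital goods instance, so the ratio against EFO_ℓ is at least λ_ℓ, which tends to λ. Theorem 1 follows. ∎

## 3. Payment curves and the proof of Theorem 2

A *curve* is a nonnegative, nondecreasing, right-continuous function x on (0,∞). Its *norm* is

$$\|x\|=\int_0^\infty\frac{x(v)}{v^2}\,dv.$$

When the norm is finite, it equals ∫dx(p)/p. If ‖x‖ ≤ a, then posting a random price with sub-probability law dx(p)/(ap) gives expected payment x(v)/a at value v. Conversely, a times the expected payment under any random price is a curve of norm at most a.

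Truthful digital goods auctions offer each bidder a random price that depends only on the other bids. So an a-competitive auction amounts to giving each bidder a curve of norm at most a, chosen from the other bids, such that Σxⱼ(vⱼ) ≥ F(v). From now on, "pays" refers to these scaled payments. We write

$$\langle p\rangle(v)=p\cdot\mathbf 1[v\ge p],$$

which is a curve of norm 1.

Fix a symmetric 2.43-competitive auction from Theorem 1, and denote its curves by μⱼ. Thus ‖μⱼ‖ ≤ 2.43 and Σμⱼ(vⱼ) ≥ F(v).

An *optimal price* is a price with at least two buyers that attains F. We use two facts repeatedly:

- Replacing a highest bid by ∞ does not change F.
- At a price with at least three buyers, deleting one bid retains at least two buyers and at least 2/3 of the revenue.

### 3.1 Without predictions

Define

$$G(v)=\max_{k\ge3}k\,v_{(k)},\qquad D(v)=\sum_j\big(F(v)-F(v_{-j})\big),$$

with G = 0 if there are fewer than three bids. We claim that

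$$D\le2F-G=\max(G,\ 4v_{(2)}-G). \tag{3}$$

If F = G = k v₍ₖ₎ with k ≥ 3, only the top k bidders contribute to D, each at most v₍ₖ₎. If F = 2v₍₂₎ > G, only the top two contribute, each at most F−2G/3. This proves (3).

For a bidder whose opponents bid u, put t = max u, g = G(∞,u), and H = F(∞,u) = max(2t,g). Give him the curve

$$x_j(v)=\min\Big(1,\frac g{2t}\Big)\mu_j(v)+\Big(2H-g-H\min\Big(1,\frac g{2v}\Big)\Big)\mathbf 1[v\ge t].$$

A bidder with no opponents gets the zero curve.

If 2t ≤ g, the second term is g(1−g/(2v))⁺, which has norm 1. So ‖xⱼ‖ ≤ 3.43. If 2t > g, then

$$\|x_j\|\le\frac{2.43\,g}{2t}+\frac{4t-g}{t}-\frac g{2t}\le4.$$

On a profile v, every multiplier of μⱼ is at least s = min(1, G(v)/(2v₍₁₎)). A highest bidder has H = F(v) and g = G(v), so his second term equals 2F−G−sF. Hence

$$\sum_jx_j(v_j)\ge2F(v)-G(v)\ge D(v). \tag{4}$$

The online auction gives each arriving bidder this curve, with the earlier bidders as his opponents. Let P_m be the set of the first m arrivals, and let Δ_m = F(P_m)−F(P_{m−1}). Given P_m, the last arrival is uniform in P_m. By (4), his expected payment is at least D(P_m)/m = E[Δ_m | P_m]. Summing over m gives F(v), so the auction is 4-competitive.

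### 3.2 With predictions

Call bidder j *correct* if vⱼ = v̂ⱼ, and *wrong* otherwise. If all earlier bidders are correct, give the arriving bidder 4⟨v̂ⱼ⟩, which is the sure price v̂ⱼ. Otherwise use the curve above. This auction is truthful and perfectly consistent.

Condition on P_m.

- If P_m contains no wrong bidder, the last arrival pays four times his value.
- If P_m contains at least two wrong bidders, the previous argument applies.
- If P_m contains exactly one wrong bidder, we ignore the payment. In this case E[Δ_m | P_m] equals D(P_m) times the probability that the wrong bidder is last.

Let i be the first wrong bidder, and let B be the set of bidders before him. Summing over m, the expected total payment minus F(v) is at least

$$\mathbb E\Big[4\sum_{j\in B}v_j-F(B)-D(B\cup\{i\})\Big].$$

If nobody is wrong, B is the set of all bidders and the last term is omitted.

Let q be the largest value in B (0 if B is empty), and let d be the sum of the others. Then F(B) ≤ 2d. By (3),

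$$D(B\cup\{i\})\le\max\big(1.5(q+d),\,4q\big)\le4q+2d.$$

So the expression inside the expectation is nonnegative. This proves Theorem 2. ∎

## 4. Proof of Theorem 3

### 4.1 Lower bound

Consider a perfectly consistent a-robust auction and the prediction (L, 1, δ, …, δ). Let bidders 3, …, n bid δ. Together they pay at most η = anδ.

When v₂ = 1, consistency forces the sure price L on bidder 1. So for 1 ≤ v₁ < L, bidder 2's curve satisfies x₂(1) ≥ 2−η. By monotonicity, for s ≥ 1,

$$\int_{rs}^\infty x_2(v)\,v^{-2}dv\le a-(2-\eta)\Big(1-\frac1{rs}\Big).$$

Integrate the inequality x₁+x₂+η ≥ 2min(v₁,v₂) over [s,L) × [rs,∞), with weight (v₁v₂)^{−2}. Letting L → ∞ and δ → 0 gives

$$\frac a{rs}+\frac1s\Big(a-2+\frac2{rs}\Big)\ \ge\ \frac{2(2+\ln r)}{rs}.$$

Multiply by rs and let s → ∞ to obtain a + r(a−2) ≥ 4 + 2 ln r. The left side increases with a, and equality holds at a = α. Hence a ≥ α.

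### 4.2 Upper bound: bidders who see no error or several errors

We construct curves of norm at most α whose payments always sum to at least F.

A bidder j with **no wrong opponent** gets α⟨v̂ⱼ⟩. This ensures perfect consistency.

For a bidder j with **at least two wrong opponents**, let Cⱼ be the sum of his correct opponents' bids. Put θⱼ = min(1, 0.7Cⱼ/F(∞,v₋ⱼ)), and give him

$$(1-\theta_j)\mu_j+(0.7+2.43\,\theta_j)\langle\hat v_j\rangle .$$

This curve has norm at most 3.13.

If at least three bidders are wrong, everybody uses this rule. Let C be the sum of the correct bids. The first terms yield at least F−0.7C, and the second terms yield at least 0.7C. So these profiles are covered.

Now suppose that exactly two bidders are wrong, with bids v ≥ t. Let y₁ ≥ y₂ ≥ … be the correct bids, with sum C. Put H_l(v) = F(∞,v,t,y₋ₗ), and define the curve

$$b(v)=\mathbf 1[v\ge t]\Big(F(v,t,y)-0.7C-1.7\sum_l\frac{y_l(C-y_l)}{H_l(v)}\Big)^+. \tag{5}$$

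The correct bidders pay at least F−b(v). Indeed, if some θ_l equals 1, then 0.7C ≥ F. Otherwise they pay at least the amount subtracted in (5). **So it suffices that the two wrong bidders together pay b(v).**

It remains to define the curves of bidders with exactly one wrong opponent. These curves must cover b, and they must also cover the profiles with a single error.

### 4.3 The cost of covering b

Let H = F(∞,t,y), let q be an optimal price for (∞,t,y), and let c be the number of indices l with y_l ≥ q. Then H = (c+2)q if q ≤ t, and H = (c+1)q if q > t.

**Lemma 5.**

(a) If c ≠ 1, then ‖b‖ ≤ 2.13.

(b) If c = 1, put d = C−y₁. There is a curve b° with ‖b°‖ ≤ 2.3 and b ≤ (b°−d/2)⁺. On [q,∞) it has the constant value β = H−0.7q ≥ 1.3q.

*Proof.* Scale so that q = 1. For v ≥ t, the deletion fact and 2y₁ ≤ H give H_l(v) ≤ max(2v, 1.5H). If v ≤ y_l, monotonicity of F gives H_l(v) ≤ H.

(a) If c = 0, then H = 2t and b ≤ 2⟨t⟩.

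Let c ≥ 2, and put e = c(c−1) and V = 0.75H. Keeping the first c terms of the sum in (5) gives

$$b(v)\le(H-0.7c-0.85e/V)^++0.85e\,(1/V-1/v)^+.$$

Therefore

$$\int_1^\infty\frac{b(v)}{v^2}dv\le(H-0.7c-0.85e/V)^++\frac{0.425\,e}{V^2}. \tag{6}$$

The last term is always at most 0.76.

Suppose t ≥ 1. Then H = c+2, and b vanishes below 1. The right side of (6) is at most:

- 2.034 + 0.095 for c = 2;
- 1.54 + 0.19 for c = 3;
- 0.94 + 0.76 for c ≥ 4, using e/H ≥ c/2.

Suppose t < 1. Then H = c+1 and e/H ≥ c/3, so (6) is at most 0.85 + 0.76. For v < 1 we have

$$b(v)\le\big(F(v,t,y)-0.7C-1.7e/(c+1)\big)^+.$$

This is zero for c ≥ 3, and at most 0.47 for c = 2. If c = 2 and t ≤ v ≤ 1/2, then F(v,t,y) ≤ min(C,3), because a price p ≤ 1/2 earns at most 4p+C−y₁−y₂ ≤ C. So b(v) = 0 there. The range v < 1 thus contributes at most 0.47, and ‖b‖ ≤ 2.08.

(b) If t ≥ 1, then H = 3, and b° = 2.3⟨1⟩ works.

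Otherwise y₁ = 1, H = 2 and 3t ≤ 2. Take

$$b^\circ(v)=\mathbf 1[v\ge t]\big(\min(\max(3t,2v),2)-0.7\big)^+.$$

The bound on b is immediate for v ≥ 1. For t ≤ v < 1, the amount subtracted in (5) is at least 0.7+1.55d, since H₁(v) ≤ 2. There are two possibilities.

- An optimal price for (v,t,y) is at most v. Then F(v,t,y) ≤ max(3t,2v)+d, and the bound follows.
- Every optimal price exceeds v. Then F(v,t,y) ≤ min(2d,2), and b(v) = 0.

If 3t ≤ 0.7, then ‖b°‖ = 2 ln(2/0.7) < 2.1. Otherwise

$$\|b^\circ\|=3-\frac{0.7}t+2\ln\frac2{3t}\le1+2\ln\frac{40}{21}<2.3,$$

with the maximum at t = 0.35. ∎

### 4.4 One wrong opponent with a moderate bid

Put Fᵢ = F(∞,v̂₋ᵢ). Suppose that bidder j's only wrong opponent is i, who bids t. Write z = v̂₋ᵢ, and let bⱼ be the curve (5) with y = z₋ⱼ. When t ≤ Fᵢ, we use the curves of the next lemma.

**Lemma 6.** If t ≤ Fᵢ, there are curves xⱼ ≥ bⱼ for j ≠ i, each of norm at most 3.13, such that Σⱼ xⱼ(zⱼ) ≥ F(t,z).

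*Proof.* Let f = F(t,z) and z* = max z. We have t ≤ f, because f ≥ 2t if t ≤ z*, and f = Fᵢ otherwise. The symbols C, H, q, c, d, β refer to the curve bⱼ under discussion.

**Case 1: z\* > max(t, 0.7f).** Choose one bidder with prediction z*. Give every other j the curve bⱼ+0.7⟨zⱼ⟩, which has norm at most 3. The chosen bidder has H = f, and it suffices that he pay f−0.7C at z*.

- If c = 0, give him 2⟨t⟩.
- If c = 1, give him b°. This suffices because q ≤ z* and q ≤ C.
- If c ≥ 2, then C ≥ f/2, so f−0.7C < z*. Give him bⱼ+⟨z*⟩.

**Case 2: z\* ≤ max(t, 0.7f).** In particular z* ≤ f. Let p be the lowest optimal price for (t,z), let k ≥ 1 be the number of j with zⱼ ≥ p, and put σ = f/k. Then σ/p = 1+1/k if t ≥ p, and σ = p otherwise.

Set xⱼ = bⱼ if zⱼ < p, and xⱼ = max(bⱼ, σ·1[v≥p]) if zⱼ ≥ p. The payments sum to at least f. We must bound the norm when zⱼ ≥ p.

*Suppose c ≠ 1.* If σ = p, the norm is at most 1+2.13. Otherwise t ≥ p, and

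$$\|x_j\|\le1+1/k+\|(b_j-\sigma)^+\|.$$

If bⱼ(f) ≥ σ, the last term is at most ‖bⱼ‖−σ/f ≤ 2.13−1/k. If bⱼ(f) < σ, it is at most (H−σ)⁺/f. This is at most 2−1/k, because H ≤ max(2t, 2z*, 1.5f) ≤ 2f.

*Suppose c = 1.* First, q ≥ p. Otherwise q < zⱼ, so q would earn H ≥ f on (t,z), contradicting the choice of p.

Second, q ≤ 0.7f. If q ≤ t, then both t and y₁ are at least q, so f ≥ 2q. If q > t, then t < q = y₁ ≤ z*, and so z* ≤ 0.7f.

Below q we have xⱼ ≤ σ·1[v≥p]+b°. From q onward,

$$x_j\le\max(\sigma,\beta-d/2)=\sigma+\beta-\min(\beta,\sigma+d/2).$$

Hence

$$\|x_j\|\le3.3+\frac1k-\min\Big(1.3,\ \frac{\sigma+d/2}{0.7f}\Big).$$

This is 3 for k = 1, and less than 3.09 for k = 2. For k ≥ 3, we have d ≥ (k−2)p and σ ≥ p ≥ f/(k+1). So σ+d/2 ≥ kf/(2k+2) ≥ 3f/8, and the bound is less than 3.1. ∎

### 4.5 One wrong opponent with a large bid

The deletion fact gives

$$t>F(\infty,y)\ \Longrightarrow\ H=2t\ \text{ and }\ b\le2\langle t\rangle. \tag{7}$$

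For t > Fᵢ, give bidder j the *default* curve

$$2\langle t\rangle+(\alpha-2)\langle\hat v_j\rangle.$$

It has norm α, and it dominates bⱼ by (7).

We now modify the pairs that contain the highest prediction. Relabel so that A = v̂₁ is the largest prediction. Then Fⱼ ≥ max(F₁, 2A) for j > 1. Put

$$\xi=\frac1A\sum_{j>1}\hat v_j,\qquad w=\min(1,\xi/7).$$

Define a *weak* curve and a *strong* curve:

$$W_t(v)=2t\cdot\mathbf 1[v\ge rt],\qquad S_t(v)=2\min(v,t)\cdot\mathbf 1[v\ge t/r].$$

Their norms are 2/r = α−2 and 2+2 ln r = α. This is where the value of α is needed.

For each j > 1, make the following replacements. The last two apply only if F₁ < A.

| Bidder | Sole wrong opponent | Opponent's bid t | New curve |
|---|---|---|---|
| 1 | j | t > Fⱼ | w·default + (1−w)(W_t + 2⟨A⟩) |
| j | 1 | t > Fⱼ | w·default + (1−w)S_t |
| j | 1 | F₁ < t < A | W_t + 2⟨v̂ⱼ⟩ |
| 1 | j | F₁ < t < rA | S_t |

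The rows do not conflict, since rA < Fⱼ. Every norm is at most α. The auction is now fully defined, and it remains to check the profiles with one or two errors.

**Exactly two wrong bidders.** If the higher bidder's curve was not replaced, he pays at least b. If it was replaced, the lower bid t exceeds F₁, so b ≤ 2t by (7).

In rows 2 and 4, the higher bidder pays at least 2t. In rows 1 and 3, he does so if his bid v is at least rt. Suppose instead that t ≤ v < rt.

- In row 1, he pays at least 2wt. His opponent uses row 2 and pays at least (1−w)S_v(t) = 2(1−w)t.
- In row 3, we have F₁ < v < rA. His opponent uses row 4 and pays S_v(t) = 2t.

**Exactly one wrong bidder i, with bid t.** There are four cases.

1. *t ≤ Fᵢ.* Lemma 6 applies unless row 4 replaced bidder 1's curve. In that case min(A,t) > F₁, and every price with at least three buyers earns at most 1.5F₁. So the benchmark is 2min(A,t) = S_t(A), which bidder 1 pays.

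2. *i = 1 and F₁ < t < A.* By row 3, the other bidders pay at least 2Σ_{j>1} v̂ⱼ ≥ F₁, and F₁ is at least the benchmark.

3. *i = 1 and t > max(F₁, A).* The benchmark is at most (1+ξ)A. Bidder 1 pays αA, and the others pay at least w(α−2)ξA. This suffices if w = 1. If w = ξ/7, it suffices because 3+ξ²/7 ≥ 1+ξ for all ξ.

4. *i > 1 and t > Fᵢ.* The benchmark is at most (2+ξ)A. Every j > 1 pays at least (α−2)v̂ⱼ. This includes i himself, since t > v̂ᵢ. Bidder 1 pays at least (2−w(4−α))A. The total suffices because

$$(\alpha-3)\xi\ \ge\ (4-\alpha)\xi/7\ \ge\ (4-\alpha)w.$$

So the payments sum to at least F on every profile. The auction is truthful, perfectly consistent and α-robust. Together with Section 4.1, this proves Theorem 3. ∎
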